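# EXISTENCE OF RESONANCES FOR ATOMS WITH AN ARBITRARY NUMBER OF ELECTRONS

Claude

*Autonomous unpublished manuscript*

> We prove that every neutral atom and every positive ion with at least two electrons has infinitely many non-real resonances. The Hamiltonian is the full Coulomb Hamiltonian with Fermi statistics, and no coupling constant is assumed small. The resonances accumulate at infinitely many ionization thresholds. Under an explicit condition on the dipole transitions of an ionic level, we also show that there are no embedded eigenvalues of large angular momentum between this level and the preceding one. Almost all Rydberg states attached to such a level are then resonances.

## 1. Introduction

This paper is concerned with the operator
$$H=\sum_{j=1}^N\Big(-\Delta_j-\frac{Z}{|x_j|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}=-\Delta+V \tag{1}$$
on $\mathcal H=\bigwedge^N L^2(\mathbb R^3;\mathbb C^2)$. We assume only that $N\ge2$ and $\zeta:=Z-N+1>0$. Let $h$ be the same operator with $N-1$ electrons. Its discrete eigenvalues will be called *levels*.

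An ion at the level $\lambda$ binds a distant electron at energies close to
$$E_n=\lambda-\frac{\zeta^2}{4n^2}. \tag{2}$$
If $\lambda$ is an excited level and $n$ is large, these energies lie in the continuum of a lower level. The states are expected to autoionize, so the numbers (2) should give rise to resonances and not to eigenvalues.

Resonances of (1) were defined through complex dilation by Balslev and Combes [1] and by Simon [2]. Simon treated autoionization with the electron repulsion as a small perturbation, that is, for large $Z$, and justified the golden rule in that regime (see also [3, Sect. XII.6]). Agmon, Herbst and Skibsted [4] showed that generic perturbations remove non-threshold embedded eigenvalues in the generalized $N$-body problem.

Mennicken and Motovilov [5] studied the underlying abstract situation: a $2\times2$ operator matrix in which the spectrum of one diagonal entry is embedded in the continuum of the other. For small coupling they constructed operator roots of the continued transfer function and obtained completeness and basis theorems for the root vectors. They identified the real isolated eigenvalues of these roots with eigenvalues of the matrix. Whether a given Hamiltonian has non-real ones is a separate question. More recently, Skibsted and Wang [6] developed a reduction of Coulomb systems at two-cluster thresholds without a smallness assumption, and derived a formula indicating that inelastic transitions occur at excited attractive thresholds.

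In physics, decay rates of states with large angular momentum are computed from the multipole expansion [7], and very long lifetimes have been observed [8]. We know of no published proof that a neutral atom, with its actual electron repulsion, has even one non-real resonance.

In the present work we prove that *every operator (1) has infinitely many non-real resonances* (Theorem 6). We attach to each level a "dark" subspace $\mathcal N$ of its eigenspace, defined by dipole matrix elements. If the states of highest orbital momentum of the level are not all dark, resonances accumulate at the level (Theorem 4). If $\mathcal N=\{0\}$, there are no embedded eigenvalues of large angular momentum between this level and the preceding one (Theorem 5). No explicit knowledge of the ion is needed. We do not estimate the widths and say nothing about small angular momenta.

The large parameter is the total orbital momentum $L$. The widths are expected to be smaller than any power of $1/L$, so an expansion of the eigenvalues cannot detect them. Instead we suppose that an eigenvalue is real. Its eigenfunction is then analytic in the hyperradius $\rho$ for $\operatorname{Re}\rho>0$. We estimate it, uniformly in $L$, beyond the rays $\arg\rho=\pm\pi/4$ and down to $|\rho|\sim\sqrt L$, deep inside the centrifugal barrier. There a Gaussian contour integral produces an obstruction of size $1/L$.

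Several ingredients are borrowed. Dilation through large angles was used by Simon [9] and Balslev [10] to exclude positive eigenvalues. The adiabatic use of $\rho$ goes back to Macek [11]. Detecting an effect beyond all orders near a complex singularity is the strategy of Kruskal and Segur [12]. Reading off the frequency of a holomorphic function from the gradient of a weight is standard in analytic microlocal analysis [13].

Sect. 2 collects known facts. In Sect. 3 we locate eigenvalues of the dilated operator near (2). Sects. 4 and 5 contain the estimate in the complex sector, and Sect. 6 derives the obstruction. The main theorems are proved in Sect. 7.

## 2. Analytic continuation of the Hamiltonian

Let $H_{N'}$ be the operator (1) with $N'\le N$ electrons, with $H_0=0$. Put $\Sigma_{N'}=\inf\sigma_{\rm ess}(H_{N'})$ and $\Sigma=\Sigma_{N-1}$. Continuing the unitary dilations $x\mapsto e^tx$ to $t=i\theta$ gives
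$$H_{N'}(\theta)=-e^{-2i\theta}\Delta+e^{-i\theta}V .$$
Continued vectors and projections carry the subscript $\theta$. A *resonance* is a **non-real** discrete eigenvalue of $H(\theta)$ for some $\theta\in(0,\pi/2)$. Eigenvalues are counted with algebraic multiplicity. Let $S_\theta=\{z:-2\theta\le\arg z\le0\}$.

We use the following standard facts on the antisymmetric subspaces, with the thresholds of those subspaces.

**(F1)** (HVZ and Zhislin theorems [3, 14].) One has $\Sigma_{N'}=\inf\sigma(H_{N'-1})>\inf\sigma(H_{N'})$.

**(F2)** ([1, 15], [3, Sect. XIII.10].) For $0\le\theta<\pi/2$,
$$\sigma(H_{N'}(\theta))\subset\sigma_{\rm disc}(H_{N'})\cup(\Sigma_{N'}+S_\theta).$$
Outside $\Sigma+S_\theta$, the essential spectrum of $H(\theta)$ consists of the rays $\lambda'+e^{-2i\theta}[0,\infty)$, where $\lambda'$ runs over the levels.

**(F3)** (Same sources.) Let $0<\theta<\pi/2$. A real non-threshold point belongs to $\sigma(H_{N'}(\theta))$ exactly when it is an eigenvalue of $H_{N'}$. It is then isolated and semisimple, with the same multiplicity. Each eigenfunction $\psi$ has an analytic continuation $\psi_\theta$, $|\theta|<\pi/2$, in the Sobolev space $H^2$.

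**(F4)** (Froese and Herbst [16].) If $H_{N'}\psi=z\psi$ and $[z,z+\varkappa^2]$ contains no threshold, then $e^{\varkappa|x|}\psi\in L^2$.

By (F3), the Phragmén–Lindelöf theorem in the radial variable and elliptic regularity, (F4) extends to
$$e^{\varkappa|x|\cos\theta}\,\partial^\beta\psi_\theta\in L^2\quad(|\beta|\le2),\qquad\text{uniformly for }|\theta|\le\pi/3. \tag{3}$$

Write $y=(x_1,\dots,x_{N-1})$, $x=x_N=r\hat x$ and $\rho^2=r^2+|y|^2$. Then
$$H=h+k+W,\qquad k=-\Delta_x-\frac\zeta r,\qquad W=\sum_{j<N}\Big(\frac1{|x-x_j|}-\frac1r\Big).$$
With the dipole operator $D=\sum_{j<N}x_j$ and $D_\pm=D_1\pm iD_2$, we have
$$W=r^{-2}\,\hat x\cdot D+O(|y|^2r^{-3})\qquad(|y|\le r/2). \tag{4}$$
We include the spin of the last electron in the space $\mathcal K$ on which $h$ acts, so that $\mathcal H\subset\mathcal K\otimes L^2(\mathbb R^3)$.

Fix a smooth function $\chi_0$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
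$$\Theta f=\sqrt N\,\mathrm{Alt}\big(\chi_0(4|y|/r)f\big),$$
where Alt is the antisymmetrizing projection. For $\mathcal K$-valued $f$ this is a sum of $N$ terms with disjoint supports, and it equals $N^{-1/2}f$ where $|y|\le r/4$.

Let $\mathbf J$, $\mathbf l$ and $\mathbf L=\mathbf J+\mathbf l$ be the orbital momenta of the ion, of the last electron and of the atom. Let $\mathcal H_L\subset\mathcal H$ be the space of highest weight vectors, defined by $L_3\psi=L\psi$ and $L_+\psi=0$. A harmonic polynomial with $L_3=L$ has degree at least $L$. Hence
$$\|\rho^{-1}\psi\|\le L^{-1}\|\nabla\psi\|,\qquad\psi\in\mathcal H_L. \tag{5}$$

From now on $\lambda$ is a fixed excited level, $\lambda_-$ is the preceding level, and $\mathcal E=\ker(h-\lambda)\subset\mathcal K$. The eigenprojection of a level $\lambda'$ is denoted by $P_{\lambda'}$. Let $J$ be the largest eigenvalue of $J_3$ on $\mathcal E$, and let $\mathcal E_J$ be its eigenspace. Choose an orthonormal basis $\phi_a$ of $\mathcal E$ with $J_3\phi_a=m_a\phi_a$, and put
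$$\ell=L-J,\qquad \ell_a=L-m_a\in[\ell,\ell+2J].$$

Let $Y_l$ be the normalized positive multiple of $(\hat x_1+i\hat x_2)^l$. For large $L$, the highest weight vectors of weight $L$ in $\mathcal E\otimes L^2(S^2)$ have an orthonormal basis
$$\Xi_a=\phi_a\otimes Y_{\ell_a}+O(L^{-1/2}),\qquad \mathbf l^2\,\Xi_a=\ell_a(\ell_a+1)\Xi_a. \tag{6}$$
Indeed, this space has dimension $\dim\mathcal E$ by the Clebsch–Gordan rule. Moreover $L_+(\phi_a\otimes Y_{\ell_a})=O(1)$, while on vectors of weight $L$ orthogonal to its kernel $L_+$ is bounded below by $\sqrt{2L+2}$.

Throughout, $L$ is large, and $C,c>0$ do not depend on $L$, $\rho$ or the spectral parameter. Inner products are linear in the second argument.

## 3. Eigenvalues of the dilated operator near a level

**Theorem 1.** *Let $M>1$. There are $C_0,c_0,\theta_0>0$ such that for large $L$ the following holds.*

*(a) If $\ell<n\le ML$, the disc $|z-E_n|\le C_0L^{-4}$ contains at least $\#\{a:\ell_a<n\}$ discrete eigenvalues of $H(\theta_0/L)$ on $\mathcal H_L$.*

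*(b) On $\mathcal H_L$, the operator $H$ has no eigenvalue in $(\lambda_-,\,E_{\ell+1}-c_0L^{-3}]$.*

*Proof.* Choose $c_0$ so that the discs $|z-E_n|\le2c_0L^{-3}$, $n\le ML+1$, are disjoint. Put $\theta=\theta_0/L$. Let $z$ either lie in the interval of (b) or satisfy $0<|z-E_n|\le c_0L^{-3}$. Set $X=L$ in the first case and $X=L^{-2}|z-E_n|^{-1}$ in the second. By (F2), the interval and the discs miss the essential spectrum of $H(\theta)$.

Let $\psi\in\mathcal H_L\cap H^2$ and $f=(H(\theta)-z)\psi$. Put $P=\sum_{\lambda'\le\lambda}P_{\lambda'}$.

*Step 1: reduction to the levels $\lambda'\le\lambda$.* Take a permutation covariant partition $\sum_j\chi_j^2=1$, homogeneous of degree zero, with $|x_j|\ge c\rho$ on $\operatorname{supp}\chi_j$. We have $H\ge h-Z/r$ and $h\ge\lambda+c-CP$. Also $\|P(1-\chi_N)\psi\|\le C\|\rho^{-1}\psi\|$. The IMS formula and (5) therefore give, on $\mathcal H_L$,
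$$\langle\psi,(H-\lambda)\psi\rangle+C\|P\psi\|^2\ge c\|\psi\|_{H^1}^2 .$$
Apply this to $\psi_j=\langle\rho\rangle^{-j}\psi$ for $j=0,1$. The dilation and the conjugation by $\langle\rho\rangle^j$ change the form by $O(L^{-1})\|\psi_j\|^2_{H^1}$. Since $P-P_\theta=O(\theta)$ and $\langle\rho\rangle/\langle r\rangle-1\le\langle y\rangle^2/\rho$, we also have
$$P\psi_j=\langle r\rangle^{-j}P_\theta\psi+O(L^{-1})\|\psi_j\|_{H^1}.$$
Hence
$$\|\psi_j\|\le C\big(\|f\|+\|\langle r\rangle^{-j}P_\theta\psi\|\big),\qquad j=0,1. \tag{7}$$

*Step 2: one-body estimates.* Fix $\lambda'\le\lambda$. Put $u=P_{\lambda',\theta}\psi$, $E=z-\lambda'$ and $G=(-\Delta_x+|E|)^{1/2}$. The function $u$ contains only partial waves $l\ge L-C$, and only $l\ge\ell$ if $\lambda'=\lambda$. On these waves $\|r^{-1}G^{-1}\|\le C/L$. We claim that
$$\|G(k(\theta)-E)^{-1}G\|\le CX. \tag{8}$$

For $\lambda'<\lambda$ this follows from
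$$-\operatorname{Im}\langle u,e^{i\theta}(k(\theta)-E)u\rangle=\sin\theta\,\|\nabla_x u\|^2+\operatorname{Im}(e^{i\theta}E)\|u\|^2\ge\tfrac\theta2\|Gu\|^2 .$$

Let $\lambda'=\lambda$, and suppose first that $z$ is in the interval or on the circle $|z-E_n|=c_0L^{-3}$. From $-\Delta_x\le2k+CL^{-2}$ we get $G^2\le CL|k-E|$. This is (8) at $\theta=0$. The form $e^{i\theta}(k(\theta)-E)-(k-E)$ is bounded by $\theta G^2$, so (8) persists if $\theta_0$ is small. Inside the circle, apply the maximum principle to the holomorphic function $(z-E_n)(k(\theta)-E)^{-1}$, replacing $G$ by the equivalent $(-\Delta_x+L^{-2})^{1/2}$. This proves (8).

*Step 3: the resolvent.* We have $(k(\theta)-E)u=P_{\lambda',\theta}(f-e^{-i\theta}W\psi)$. By (3), (4) and Hardy's inequality, $\|rP_{\lambda',\theta}W\psi\|\le C\|\psi_1\|$. So (7) and (8) yield
$$\|Gu\|\le CX\big(\|G^{-1}P_{\lambda',\theta}f\|+L^{-1}\|\psi_1\|\big),\qquad \|\psi_1\|\le C\Big(\|f\|+L^{-1}\sum_{\lambda'\le\lambda}\|Gu\|\Big).$$
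If $XL^{-2}$ is small, the term with $\psi_1$ can be absorbed. Taking $f=0$ and using (F3) proves (b). In the discs we have $G\ge c/L$, so for large $C_0$
$$\|(H(\theta)-z)^{-1}\|\le C|z-E_n|^{-1}\qquad\text{if }C_0L^{-4}\le|z-E_n|\le c_0L^{-3}. \tag{9}$$

*Step 4: trial functions.* For $\ell_a<n$, let $u_a$ be the normalized product of $\Xi_{a,\theta}$ and the dilated hydrogenic radial function with quantum numbers $(n,\ell_a)$. Pair its eigenvalue equation with $r^{-2j}u_a$ and use the centrifugal term. For each fixed $j$ this gives
$$\ell\,\|r^{-j-1}u_a\|\le\|r^{-j}\nabla_xu_a\|\le CL^{-1}\|r^{-j}u_a\|.$$
By (3) and (4), the functions $\Theta u_a$ are therefore asymptotically orthonormal and satisfy $(H(\theta)-E_n)\Theta u_a=O(L^{-4})$. By (9), the Riesz projection for the outer circle changes them by $O(L^{-1})$. This proves (a). $\square$

## 4. The basic equation in the hyperradius

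Let $\mathbb S$ be the unit sphere of $\mathbb R^{3N}$, and let $\mathfrak S_L$ be the analogue of $\mathcal H_L$ on $\mathbb S$. Put $\psi[\rho]=\rho^{(3N-1)/2}\psi(\rho\,\cdot)|_{\mathbb S}$. In this representation
$$H=-\partial_\rho^2+\frac\Lambda{\rho^2}+\frac V\rho=-\partial_\rho^2+\frac{\ell(\ell+1)}{\rho^2}-\frac\zeta\rho+A(\rho), \tag{10}$$
where
$$\Lambda=-\Delta_{\mathbb S}+\frac{(3N-1)(3N-3)}4,\qquad A(\rho)=\frac{\Lambda-\ell(\ell+1)}{\rho^2}+\frac{V+\zeta}\rho .$$
We use (10) for complex $\rho$ as well. Note that $A(\rho)^*=A(\bar\rho)$.

If $\Psi\in\mathcal H_L$ is an eigenfunction with eigenvalue in $(\lambda_-,\lambda)$, then by (F3) the function $\Psi[\rho]$ is holomorphic in $\operatorname{Re}\rho>0$ with values in $H^2(\mathbb S)$. It satisfies $\|\Psi[\rho]\|=O(|\rho|^{-1/2})$ in closed subsectors.

The small parameter of this section is
$$\alpha=L/|\rho|^2 .$$
On $\mathbb S$ we use the coordinates $\eta=y/\rho$ and $\hat x$. The measure is $(1-|\eta|^2)^{1/2}d\eta\,d\hat x$, and
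$$-\Delta_{\mathbb S}=-\Delta_\eta+(\eta\cdot\nabla_\eta)^2+(3N-2)\,\eta\cdot\nabla_\eta+\frac{\mathbf l^2}{1-|\eta|^2}. \tag{11}$$
Define
$$U_a(\rho)=\Theta\big(\rho^{3(N-1)/2}\,\Xi_a(\rho\eta,\hat x)\big)\in\mathfrak S_L,$$
and let $\mathcal U(\rho)$ be the span of these vectors. A dot denotes $\rho\partial_\rho$.

**Lemma 1.** *For $|\arg\rho|\le\pi/3$ and $\alpha\le1$, the vectors $U_a$ and $\dot U_a$ are bounded, and*
$$(A(\rho)-\lambda)U_a=\frac{\ell_a(\ell_a+1)-\ell(\ell+1)}{\rho^2}\,U_a+O(\alpha^2+|\rho|^{-2}),$$
$$\langle U_a(\bar\rho),U_{a'}(\rho)\rangle=\delta_{aa'}+O(|\rho|^{-2}).$$
*For real $\rho$ one also has $\langle\dot U_a,U_{a'}\rangle=O(\rho^{-2})$.*

*Proof.* The operator $-\rho^{-2}\Delta_\eta$ and the potential of the ion together act on $\Xi_a$ as $\lambda$. The last term of (11) gives the displayed main term, with an error $O(\alpha^2|\rho\eta|^2)$. By (3) and (4), all other terms, including the commutator with the cutoff, are $O(|\rho|^{-2})$. The second formula follows from (3) and the invariance of the pairing under dilation. The last formula holds because $y\cdot\nabla_y+\frac32(N-1)=-\frac14[h,|y|^2]$ has no matrix elements within $\mathcal E$. $\square$

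Let $\mathcal C=\{\mu\ne0:\pi/12\le\arg\mu\le11\pi/12\}$.

**Lemma 2.** *There are $g,C_1>0$ such that, for large $L$, small $\alpha$, $0\le\arg\rho\le\pi/3$ and $u\in\mathfrak S_L\cap H^2$,*
$$\operatorname{dist}(u,\mathcal U(\rho))\le C\|(A(\rho)-\lambda)u\|+C\alpha\|u\|. \tag{12}$$
*If moreover $|\mu|\ge C_1\alpha$, and either $\mu\in\mathcal C$ or $|\mu|\le g$, then*
$$|\mu|\,\|u\|\le C\|(A(\rho)-\lambda-\mu)u\|. \tag{13}$$

*Proof.* Write $\rho=Re^{i\theta}$ and $B=R^{-2}(-\Delta_{\mathbb S}-L^2)$. Then $A(\rho)=e^{-2i\theta}B+\rho^{-1}V+O(\alpha+R^{-1})$. Let $\mathsf a=(e_3\times x_j)_j$ be the vector field of rotations on $\mathbb S$, so that $|\mathsf a|\le1$. Since $L_3u=Lu$,
$$R^2\langle u,Bu\rangle=\|(\nabla_{\mathbb S}-iL\mathsf a)u\|^2+L^2\langle u,(1-|\mathsf a|^2)u\rangle. \tag{14}$$
The diamagnetic and Hardy inequalities give $\|\rho^{-1}Vu\|\le C\|(B+1)^{1/2}u\|$. A Neumann series now proves (13) for all sufficiently large $\mu\in\mathcal C$.

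The rest depends on the following assertion.

(∗) *Suppose that along a sequence $L\to\infty$, $\alpha\to0$, $\|u\|=1$ and $(A(\rho)-\lambda-\mu)u\to0$, with a fixed $\mu\in\mathcal C\cup\{0\}$. Then $\mu=0$ and $\operatorname{dist}(u,\mathcal U(\rho))\to0$.*

The norms $\|Bu\|$ are bounded. After passing to a subsequence we may therefore take $\theta$ fixed.

*Step 1: two electrons cannot both be far away.* Consider
$$T=\sum_{j=1}^Nt_j,\qquad t_j=(-i\nabla_j-\alpha\,e_3\times x_j)^2+\alpha^2(x_j\cdot e_3)^2\ge0 .$$
For functions with $L_3=L$, and with real hyperradius $\varrho$, one has
$$T=-\partial_\varrho^2+\varrho^{-2}(\Lambda-L^2)+(L/\varrho-\alpha\varrho)^2 .$$
Fix a large $R_0$ and a normalized $\varphi\in C_c^\infty(-1,1)$. Define $\psi[\varrho]=R_0^{-1/2}\varphi((\varrho-R)/R_0)\,u$. Then $\|\psi\|=1$, $\|T\psi\|\le C$, and
$$\|(e^{-2i\theta}T+e^{-i\theta}V-\lambda-\mu)\psi\|\le CR_0^{-2}+o(1).$$

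At least one of the shells $8^iR_0<|x|<8^{i+1}R_0$, $0\le i\le N$, contains no electron. This gives a finite partition of unity by fixed smooth functions $\chi$ of $|x_1|/R_0,\dots,|x_N|/R_0$ with the following properties. Each $\chi$ comes with a set $I$ of inner electrons and is symmetric in them. On its support the inner electrons are within $CR_0$ of the nucleus. The others are at distance at least $R_0$ from the nucleus and from the inner ones. Consequently
$$\|(H_{|I|}(\theta)\otimes1+1\otimes G_{\rm out}-\lambda-\mu)\chi\psi\|\le CR_0^{-1}+o(1), \tag{15}$$
where
$$G_{\rm out}=e^{-2i\theta}\sum_{j\notin I}t_j+e^{-i\theta}\sum_{i<j;\ i,j\notin I}|x_i-x_j|^{-1}.$$

Let $|I|\le N-2$ and $\kappa=e^{5\pi i/12}$. The numerical range of $G_{\rm out}$ lies in $S_\theta$, so $-\kappa G_{\rm out}$ generates a contraction semigroup. By (F1) and (F2), the spectrum of $\kappa(H_{|I|}(\theta)-\lambda-\mu)$ has real part at least $(\Sigma-\lambda)\operatorname{Re}\kappa>0$. The corresponding analytic semigroup therefore decays exponentially. The tensor product of the two semigroups shows that the operator in (15) has a uniformly bounded inverse.

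Thus $\|\chi\psi\|\le CR_0^{-1}+o(1)$ for these $\chi$. Let $r_2$ be the second largest of the numbers $|x_j|$, for $x\in\mathbb S$. We have proved that
$$\lim_{R_1\to\infty}\ \limsup\ \|1_{\{Rr_2>R_1\}}u\|=0. \tag{16}$$

*Step 2: one electron is far away.* Put $y=R\eta$ and $\tilde u=\chi_0(|y|/R_1)u$. By (16), $u$ is approximated by the sum of the $N$ signed permuted copies of $\tilde u$. The cutoff is rotation invariant, so by (14)
$$\|(A(\rho)-\lambda-\mu)\tilde u\|\le CR_1^{-1}+o(1).$$
The triangle rule for angular momenta gives $|\mathbf l^2-L^2|\le CL(1+\mathbf J^2)$. By (11), on functions supported in $|y|\le2R_1$ the difference $A(\rho)-h(\theta)$ therefore tends to zero as an operator from $H^2_y$ to $L^2$. Hence
$$\|(h(\theta)-\lambda-\mu)\tilde u\|\le CR_1^{-1}+o(1).$$
Since $R_1$ is arbitrary, (F2) forces $\mu=0$. By (F3), $\tilde u$ is then close to $P_{\lambda,\theta}\tilde u$, which is a combination of the $\Xi_{a,\theta}$. This proves (∗).

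*Step 3: conclusion.* By (∗), $\|u\|\le C\|(A(\rho)-\lambda)u\|$ for $u\perp\mathcal U(\rho)$. With Lemma 1 this gives (12).

Now let $f=(A(\rho)-\lambda-\mu)u$. Pairing with $U_a(\bar\rho)$ gives $|\mu|\,|\langle U_a(\bar\rho),u\rangle|\le C(\|f\|+\alpha\|u\|)$. Together with (12), for $|\mu|\le1$ this yields
$$\|u\|\le C|\mu|^{-1}\|f\|+C\big(|\mu|+\alpha/|\mu|\big)\|u\|.$$
This is (13) for $C_1\alpha\le|\mu|\le g$, if $g$ is small and $C_1$ is large. On the remaining compact part of $\mathcal C$, (13) follows from (∗). $\square$

## 5. Estimate of solutions in a sector

In this section $z$ is real. Put
$$s=\frac{\rho}{2\sqrt L},\qquad \omega(\rho)=s^\nu e^{b\rho},\qquad \beta=\nu+b\rho .$$
We treat two cases together:
$$\begin{aligned}
&\text{Case I:}&&|z-E_{\ell+1}|\le C_0L^{-4},&&\nu=\ell+\tfrac32,&&b=-\zeta/(2\nu);\\
&\text{Case II:}&&0<\lambda-z\le\zeta^2/\nu^2,&&\nu=\ell+2J+\tfrac32,&&b=10\zeta/\nu .
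\end{aligned}$$
Call an index $a$ *active* if $\ell_a+1<\nu$. In Case I this means $\phi_a\in\mathcal E_J$. In Case II all indices are active.

For $w=\omega v$, formula (10) becomes
$$\frac{(H-z)w}\omega=-\frac{\ddot v+(2\beta-1)\dot v}{\rho^2}+\Big(A(\rho)-\lambda+\frac{\ell(\ell+1)-\nu(\nu-1)}{\rho^2}+\mathsf e\Big)v, \tag{17}$$
where
$$\mathsf e=\lambda-z-b^2-\frac{\zeta+2\nu b}{\rho}.$$
In Case I, $\mathsf e=b^2\nu^{-1}(1+O(L^{-1}))$ is a positive constant. In Case II, $\mathsf e<0$ for real $\rho$, and $|\mathsf e|\asymp b\nu/|\rho|+b^2$ for $|\arg\rho|\le\pi/3$. Put $q=\alpha+|\mathsf e|$. In both cases $|\beta|\,|\rho|^{-2}\le Cq$.

For a small constant $\alpha_1\le1/4$ define $\rho_1=\sqrt{L/\alpha_1}$ and
$$\delta(\rho)=\cos\Big(2|\arg\rho|-\frac\pi6\Big)-\frac{\rho_1^2}{|\rho|^2},\qquad \Omega=\{\rho:|\arg\rho|<\pi/3,\ \delta(\rho)>0\}.$$
On $\Omega$ we have $\alpha\le\alpha_1$ and $|s|\ge1$. Also $\mathsf e\to0$ uniformly on $\Omega$ as $L\to\infty$.

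**Theorem 2.** *There are $\tau,\alpha_1,C>0$ such that for large $L$ the following holds in both cases. Let $w$ be holomorphic in $\operatorname{Re}\rho>0$ with values in $\mathfrak S_L\cap H^2$. Suppose that, in the sector $|\arg\rho|\le\pi/3$, one has $\|w\|+\|\dot w\|=O(|\rho|^{-1/2})$ at zero, $w/\omega\to0$ at infinity, and*
$$\|(H-z)w\|\le\mathcal F\,q\,|\omega|\max(1,|s|^{-2J-1}) \tag{18}$$
*for some number $\mathcal F$. Suppose also that*
$$\langle U_a(2\rho_1),w(2\rho_1)\rangle=0\quad\text{for all active }a. \tag{19}$$
*Then $\|w\|\le C\mathcal F\,\delta^{-\tau}|\omega|$ in $\Omega$.*

*Proof.* We first choose $\tau$ large, then $\alpha_1$ small, and then $L$ large. The constants $C,c$ in this proof do not depend on $\alpha_1$. In Steps 1–3 they do not depend on $\tau$ either.

Let $v=w/\omega$. The maximum $\mathcal M=\max_\Omega\delta^\tau\|v\|$ is attained at a point $\rho_*$. We may assume that $\|v(\rho_*)\|>\mathcal F$. By reflection we may also assume that $\theta=\arg\rho_*\ge0$. In Steps 1–3 we suppose that $\delta_*=\delta(\rho_*)\le1/100$, and we prove that $\mathcal M\le C\mathcal F$.

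*Step 1: the frequency at the maximum.* Put
$$\gamma=\frac{2\tau}{\delta_*}\Big(\frac{\rho_1^2}{|\rho_*|^2}+i\sin\Big(2\theta-\frac\pi6\Big)\Big)=\frac{2\tau}{\delta_*}\big(e^{i(2\theta-\pi/6)}-\delta_*\big).$$
Near $\rho_*$, the function $\delta$ is bounded below by the smooth function obtained on replacing $|\arg\rho|$ by $\arg\rho$. Expand the logarithm of that function to second order in $\log\rho$. This gives
$$\|(\rho/\rho_*)^\gamma v(\rho)\|\le C\|v(\rho_*)\|\qquad\text{for }|\log(\rho/\rho_*)|\le\delta_*\tau^{-1/2}.$$
By Cauchy's inequalities, at $\rho_*$ we have
$$\|\dot v+\gamma v\|\le C\tau^{-1/2}|\gamma|\,\|v\|,\qquad\|\ddot v-\gamma^2v\|\le C\tau^{-1/2}|\gamma|^2\|v\|.$$
At $\rho=\rho_*$ define
$$\mu_0=-\frac{\gamma(2\beta-\gamma)}{\rho^2},\qquad\mu=\mu_0-\mathsf e,\qquad Q=\frac{|\gamma|(L+|b\rho|+|\gamma|)}{|\rho|^2}\ge\tau\alpha .$$
Then (17) and (18) give
$$\|(A(\rho_*)-\lambda-\mu)v\|\le\mathcal Fq+C\tau^{-1/2}Q\|v\|. \tag{20}$$

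*Step 2: regularity at the origin.* We show that $\operatorname{Re}\gamma\le\nu/5$ if $|\rho_*|\le10\rho_1$.

On the ray $\rho=e^{t+i\theta}$, the function $\tilde w=\rho^{-1/2}w$ satisfies
$$\partial_t^2\tilde w=\big(\Lambda+\tfrac14+\rho V-z\rho^2\big)\tilde w-\rho^{3/2}(H-z)w .$$
For $|\rho|\le10\rho_1$, the real part of the operator in brackets is at least $a_0^2$, where $a_0=0.9L$. So $F=\|\tilde w\|$ satisfies $F''\ge a_0^2F-\|\rho^{3/2}(H-z)w\|$ in the sense of distributions. Integrating $(e^{a_0t}(F'-a_0F))'$ from $-\infty$ to $t_*=\log|\rho_*|$, we obtain
$$F'(t_*)\ge a_0F(t_*)-\int_{-\infty}^{t_*}e^{a_0(t-t_*)}\|\rho^{3/2}(H-z)w\|\,dt .$$
Here $q|\rho|^2\le CL$, and the resulting majorant from (18) increases with $t$. The integral is therefore at most $C\mathcal F|\rho_*|^{-1/2}|\omega(\rho_*)|\le CF(t_*)$. At the maximum point, however, $F'/F=\operatorname{Re}(\beta-\gamma)-\frac12$. The assertion follows.

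*Step 3: the position of $\mu$.* We claim that
$$|\mu|\ge c(Q+|\mathsf e|),\qquad\text{and either }\mu\in\mathcal C\text{ or }|\mu|\le g. \tag{21}$$
The argument of $-\gamma/\rho_*^2$ differs from $5\pi/6$ by at most $0.011$. It remains to examine $2\beta-\gamma=2\nu+2b\rho_*-\gamma$.

If $|\rho_*|\le10\rho_1$, then $b\rho_*=o(1)$, $0<\operatorname{Re}\gamma\le\nu/5$ and $\operatorname{Im}\gamma\ge-0.6\operatorname{Re}\gamma$. Hence $-\pi/2\le\arg(2\beta-\gamma)\le0.1$ and $|\mu_0|\asymp Q$.

If $|\rho_*|\ge10\rho_1$, then $\theta$ is within $0.011$ of $\pi/3$, and $\arg\gamma$ is within $0.011$ of $\pi/2$. Up to these errors, the three terms $2\nu$, $2b\rho_*$, $-\gamma$ have arguments $0,-2\pi/3,-\pi/2$ in Case I and $0,\pi/3,-\pi/2$ in Case II. They lie in a fixed cone of opening less than $\pi$, so again $|\mu_0|\asymp Q$.

In Case I it follows that
$$\pi/6-0.05\le\arg\mu_0\le5\pi/6+0.15. \tag{22}$$
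Since $\mathsf e$ is real and tends to zero, this proves (21) in Case I.

Consider Case II. If $|\mu|>g$, then $b\rho_*=o(|\gamma|)$, because a bound $|\gamma|\le Cb|\rho_*|$ implies $Q\le C'|\mathsf e|\to0$. So (22) holds, and $\mu\in\mathcal C$.

For the lower bound in (21), it suffices to prove $|\mu|\ge c|\mathsf e|$. This is clear if $|\gamma|\ge C_2b|\rho_*|$ with $C_2$ large. Otherwise $|\rho_*|\ge cL$, and
$$\operatorname{Re}\gamma\le2|\gamma|\rho_1^2|\rho_*|^{-2}=o(b|\rho_*|).$$
We use the identity
$$\rho_*^2\mu=(\beta-\gamma)^2-\big(\nu^2-\zeta\rho_*+(\lambda-z)\rho_*^2\big).$$
It gives
$$|\rho_*^2\mu|\ge(\nu+0.4\,b|\rho_*|)^2-(\nu+0.1\,b|\rho_*|)^2\ge c|\rho_*^2\mathsf e|,$$
and (21) is proved.

For large $\tau$, (21) allows us to apply (13) to (20) and to absorb the last term. The result is $\mathcal M\le\|v(\rho_*)\|\le C\mathcal F$.

*Step 4: reduction to the real axis.* Suppose now that $\delta_*>1/100$. Apply the two-constants theorem to $\log\|v\|$ in the domain $\{\delta>1/200\}\setminus[2\rho_1,\infty)$. In this domain $\|v\|\le200^\tau\mathcal M$. In the variable $\log(\rho/\rho_1)$ the domain is fixed and is asymptotic to a slit half-strip. So the harmonic measure of the slit is bounded below on $\{\delta\ge1/100\}$. Since $\mathcal M\le\|v(\rho_*)\|$, we conclude, whatever the size of $\delta_*$, that
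$$\mathcal M\le C\Big(\mathcal F+\sup_{\rho\ge2\rho_1}\|v(\rho)\|\Big). \tag{23}$$

*Step 5: the real axis.* Let $\rho\ge2\rho_1$ and put $\mathcal R=\mathcal F+\alpha_1\mathcal M$. Cauchy's inequalities bound $v$, $\dot v$ and $\ddot v$ by $C\mathcal M$. By (17), $\|(A(\rho)-\lambda)v\|\le Cq(\mathcal F+\mathcal M)$, and here $q\le\alpha_1$. So (12) gives
$$v=\sum_av_aU_a+O(\mathcal R),\qquad v_a=\langle U_a,v\rangle .$$
By Lemma 1, $\langle\dot U_a,v\rangle=O(\mathcal R)$. Pair (17) with $U_a$. The term $\rho^{-2}(\ddot v-\dot v)$ is $O(q\mathcal M/L)$, and we are left with first order equations:
$$-\frac{2\beta}{\rho^2}\,\dot v_a+\Big(\frac{2\nu(\ell_a+1-\nu)}{\rho^2}+\mathsf e\Big)v_a=O(q\mathcal R). \tag{24}$$
Each $v_a$ tends to zero at infinity.

In Case II the bracket in (24) is at most $-cq$, and $v_a(2\rho_1)=0$. Multiply (24) by $\bar v_a$ and take the real part at a maximum of $|v_a|$. This gives $|v_a|\le C\mathcal R$.

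In Case I with $a$ not active, the bracket is at least $cq$, and the same argument applies. It remains valid if the maximum is at $2\rho_1$, because there $\beta>0$ and $\operatorname{Re}(\bar v_a\dot v_a)\le0$.

In Case I with $a$ active, put $t=|b|\rho/\nu$. Then (24) reads
$$(1-t)\big(2\dot v_a+(1+t)v_a\big)=O\big((1+t^2)\mathcal R\big).$$
The second factor on the left is thus $O((1+t)\mathcal R\,\alpha_1^{-1/2})$ for $|t-1|\ge\alpha_1^{1/2}$. It is $O(\mathcal M)$ for $|t-1|\le\alpha_1^{1/2}$. Variation of constants, starting from $v_a(2\rho_1)=0$, gives
$$|v_a|\le C\big(\alpha_1^{-1/2}\mathcal R+\alpha_1^{1/2}\mathcal M\big).$$

Altogether $\|v\|\le C(\alpha_1^{-1/2}\mathcal F+\alpha_1^{1/2}\mathcal M)$ on $[2\rho_1,\infty)$. Insert this in (23) and fix $\alpha_1$ small. $\square$

## 6. Properties of real eigenvalues

We compare eigenfunctions with the explicit functions
$$\psi_a=\Theta\big(\Xi_a\,r^{-1}f_a(r)\big),\qquad f_a(r)=\Big(\frac r{2\sqrt L}\Big)^{\ell_a+1}\exp\Big(-\frac{\zeta r}{2(\ell_a+1)}\Big).$$
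The function inside $\Theta$ is an eigenfunction of $h+k$ with eigenvalue $E_{\ell_a+1}$.

**Lemma 3.** *Let $L$ be large, and let $\Psi\in\mathcal H_L$ be an eigenfunction of $H$ whose eigenvalue $z$ falls under Case I or Case II. There are coefficients $d_a$, with $a$ active, such that $\phi_\Psi:=\sum d_a\phi_a\ne0$ and $w=\Psi-\sum d_a\psi_a$ satisfies*
$$\|w[\rho]\|\le CL^{-1}\|\phi_\Psi\|\,\delta^{-\tau}|\omega|\quad\text{in }\Omega. \tag{25}$$
*In Case I, orthogonal eigenfunctions $\Psi,\Psi'$ satisfy $\langle\phi_\Psi,\phi_{\Psi'}\rangle=o(1)\|\phi_\Psi\|\,\|\phi_{\Psi'}\|$ as $L\to\infty$.*

We call $\phi_\Psi$ the *profile* of $\Psi$.

*Proof.* Substitute $r=\rho(1-|\eta|^2)^{1/2}$ and use (3). At $\rho=2\rho_1$ we find $\psi_a[\rho]=f_a(\rho)(U_a+O(\alpha_1))$. So, with $\alpha_1$ small, there is a unique choice of the $d_a$ for which $w$ satisfies (19).

In the whole sector $|\arg\rho|\le\pi/3$, (3) and (4) give
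$$\|(H-z)\psi_a[\rho]\|\le C\big(|\rho|^{-2}+|z-E_{\ell_a+1}|\big)|f_a(\rho)|.$$
Here the commutator with the cutoff is harmless, because $(1-|\eta|^2)^{\ell_a/2}\le e^{-cL}$ on its support.

We have $|\rho|^{-2}\le q/L$. In Case I, $|z-E_{\ell_a+1}|\le Cq/L$. In Case II, $|z-E_{\ell_a+1}|\,|e^{-b\rho}|\le C|\rho|^{-2}$. Hence (18) holds with $\mathcal F=CL^{-1}\|\phi_\Psi\|$.

The quotient $w/\omega$ vanishes at infinity. In Case I this follows from (3), since $\lambda-z>b^2$. Theorem 2 now gives (25). If $\phi_\Psi$ were zero, $\Psi$ would vanish on $\Omega$, and hence identically.

It remains to prove the last assertion. In Case I all active $f_a$ coincide, and the explicit Gamma integrals give $\|\omega\|_{L^2(0,\infty)}\le CL^{3/4}\|f_a\|$. So on $\rho\ge2\rho_1$ the $L^2$ norm of $w$ is $O(L^{-1/4})\|\phi_\Psi\|\,\|f_a\|$. By (5), the region $\rho\le2\rho_1$ carries a fraction $O(L^{-1/2})$ of the norms of $\Psi$ and of the $\psi_a$. Finally, the functions $\psi_a/\|f_a\|$ are asymptotically orthonormal. $\square$

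Define the *dark subspace* of the level $\lambda$ by
$$\mathcal N=\big\{\phi\in\mathcal E:\ P_{\lambda'}\big(2(\lambda-\lambda')D_-+D_+\big)\phi=0\ \text{ for all levels }\lambda'<\lambda\big\}. \tag{26}$$

**Theorem 3.** *Consider eigenfunctions as in Lemma 3 along a sequence $L\to\infty$, normalized by $\|\phi_\Psi\|=1$. Every limit point $\phi$ of their profiles belongs to $\mathcal N$.*

*Proof.* Pass to a subsequence with $\phi_\Psi\to\phi$. Let $h\phi'=\lambda'\phi'$ and $J_3\phi'=m'\phi'$, where $\lambda'<\lambda$. Put $p=\sqrt{\lambda-\lambda'}$ and $l=L-m'$. For a large fixed $K$, consider the test function
$$\Phi=\chi_K\,\phi'(y)\,Y_l(\hat x)\,r^{-1}\Big(\frac r{2\sqrt L}\Big)^{-l}\exp\frac{p^2r^2}{4L},\qquad\chi_K=\chi_0\big(\sqrt L\,|\eta|-K+1\big).$$
Let $\Gamma$ be the contour $ps=K+te^{\pm7\pi i/24}$, $t\ge0$, oriented upwards. For large $K$ we have $\delta\ge1/5$ on $\Gamma$. On this contour $e^{p^2s^2}$ has Gaussian decay, and
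$$\operatorname{Re}(p^2s^2-2Kps)=-K^2-t^2\sin(\pi/12). \tag{27}$$
Integration by parts in (10) gives
$$L\int_\Gamma\big\langle\Phi[\bar\rho],(H-z)w[\rho]\big\rangle\,ds=L\int_\Gamma\big\langle(H-z)\Phi[\bar\rho],w[\rho]\big\rangle\,ds. \tag{28}$$
We let $L\to\infty$ with $K$ fixed. On $\operatorname{supp}\chi_K$ we have $(1-|\eta|^2)^{-(l+1)/2}\le2e^{(K+1)^2/2}$, and $\nu-l$ is constant. By (25), dominated convergence applies on both sides.

*The right-hand side.* Without the cutoff, $H-z$ acts on $\Phi$ as multiplication by
$$\lambda-z+p^2\Big(\frac{l-1/2}L-1\Big)-\frac{p^4r^2}{4L^2}-\frac\zeta r+W .$$
For fixed $s$ this tends to zero on $\operatorname{supp}\chi_K$. By (25), only the commutator with $\chi_K$ contributes in the limit.

The commutator is supported where $|\rho\eta|\ge2K|s|$. Since $\lambda'+p^2<\Sigma$, we may use (3) for $\phi'$ with $\varkappa=p$. On that set, the dilated $\phi'$ and its gradient therefore have norm $O(e^{-2Kp\operatorname{Re}s})$. By (11), (25) and (27), the upper limit of the modulus of the right-hand side of (28) is at most
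$$CK\,e^{(K+1)^2/2}\int_\Gamma|s|^{\nu-l}\,\big|e^{p^2s^2-2Kps}\big|\,|ds|\le CK^Ce^{-K^2/2+K}. \tag{29}$$

*The left-hand side.* On $\operatorname{supp}\chi_K$,
$$(H-z)w=-N^{-1/2}\sum_ad_a\,(W+E_{\ell_a+1}-z)\,\Xi_a\,r^{-1}f_a(r).$$
The energy differences are $O(L^{-2})$ and do not contribute. By (4), $LW$ may be replaced in the limit by $\hat x\cdot D/(4s^2)$. The product of the radial factors tends to $s^{1+m'-m_a}e^{p^2s^2}$.

The angular integral $\langle Y_l,\hat x\cdot D\,Y_{\ell_a}\rangle$ tends to $D_\mp/2$ if $m'=m_a\mp1$, and it vanishes otherwise. Removing $\chi_K$ costs $O(K^Ce^{-K^2})$, again by (3) and (27). Without the cutoff, the matrix elements in $y$ do not depend on the dilation. By (6), the limit of the left-hand side is, up to this error,
$$-\frac1{8\sqrt N}\int_\Gamma e^{p^2s^2}\big\langle\phi',(s^{-2}D_-+D_+)\phi\big\rangle\,ds=-\frac{i\sqrt\pi}{8p\sqrt N}\,\big\langle\phi',(2p^2D_-+D_+)\phi\big\rangle .$$
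Here we used $\int_\Gamma e^{p^2s^2}ds=i\sqrt\pi/p$ and one integration by parts.

The last expression does not depend on $K$. Letting $K\to\infty$ in (29) shows that it is zero. $\square$

## 7. Existence of resonances

**Theorem 4.** *For all large $L$, the disc $|z-E_{L-J+1}|\le C_0L^{-4}$ contains at least*
$$\dim\mathcal E_J-\dim(\mathcal E_J\cap\mathcal N)$$
*resonances of $H$ on $\mathcal H_L$. In particular, if $P_{\lambda'}D\phi\ne0$ for some $\phi\in\mathcal E_J$ and some $\lambda'<\lambda$, then infinitely many resonances converge to $\lambda$.*

*Proof.* By Theorem 1(a), the disc contains at least $\dim\mathcal E_J$ eigenvalues of the dilated operator. By (F3), the real ones are eigenvalues of $H$ with the same multiplicities, and they fall under Case I.

Suppose that for infinitely many $L$ there are $d$ orthogonal eigenfunctions with eigenvalues in the disc. By Lemma 3 and Theorem 3, their normalized profiles converge along a subsequence to $d$ orthonormal vectors of $\mathcal E_J\cap\mathcal N$. This proves the first assertion.

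If $\phi\in\mathcal E_J\cap\mathcal N$, then $P_{\lambda'}D_\pm\phi=0$, because the two terms in (26) have different values of $J_3$. Applying $J_+$ to $P_{\lambda'}D_-\phi$ gives $P_{\lambda'}D_3\phi=0$ as well. This proves the second assertion. $\square$

**Theorem 5.** *Suppose that $\mathcal N=\{0\}$. Then there is $L_0$ such that $H$ has no eigenvalue in $(\lambda_-,\lambda)$ with total orbital momentum $L\ge L_0$. As $n\to\infty$, the disc $|z-E_n|\le n^{-7/2}$ contains at least $(1-o(1))\,n^2\dim\mathcal E$ resonances of $H$.*

Note that $n^2\dim\mathcal E$ is the full number of unperturbed states in the $n$-th shell.

*Proof.* By Theorem 1(b), any such eigenvalue falls under Case II when $L$ is large. If these existed for arbitrarily large $L$, Theorem 3 would give a unit vector in $\mathcal N$.

Thus all eigenvalues in Theorem 1(a) are non-real. Counting all values of $L_3$, each $L$ with $n/M\le L<n-J$ contributes at least $(2L+1)\dim\mathcal E$ resonances. Sum over $L$, let $n\to\infty$, and then let $M\to\infty$. $\square$

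**Remark 1.** Suppose that $\lambda$ is a single term, that is, the eigenspace of the ion is irreducible under the separate rotations of positions and of spins. Then $\mathcal N=\{0\}$ in each of the following situations:

- $D$ connects $\lambda$ to a lower term of orbital momentum $J+1$;
- $J\ge2$, and $D$ connects $\lambda$ to terms of orbital momentum $J-1$ at two different lower levels.

To see this, put $t=\sqrt{2(\lambda-\lambda')}$. Then $t^{J_3}(t^2D_-+D_+)t^{-J_3}=2tD_1$. By the Wigner–Eckart theorem, the component of $D_1$ from $J$ to $J+1$ is injective. The component from $J$ to $J-1$ has the kernel $J_1=\pm J$. Realize the representation on binary forms of degree $2J$. The corresponding kernel in (26) is then spanned by $(\xi_1\pm t\xi_2)^{2J}$. For $2J\ge3$, two such kernels with different $t>0$ intersect trivially.

Some condition on the level is necessary. For example, helium has embedded eigenvalues of unnatural parity below its second level.

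It remains to show that Theorem 4 applies to every atom.

**Lemma 4.** *There are levels with arbitrarily large $J$. Moreover, there is $J_0=J_0(N,Z)$ such that every level with $J\ge J_0$ is excited and satisfies $\mathcal E_J\cap\mathcal N=\{0\}$.*

*Proof.* Take a ground state of $H_{N-2}$ with a definite third component $m_0$ of the orbital momentum, and cut it off at radius $R/2$. Multiply it by $R^{-3/2}\varphi(r/R)Y_l$ with $\varphi\in C_c^\infty(1,2)$, and antisymmetrize. For fixed $l$ the energy is $\Sigma-c/R+O(R^{-2})$, which is less than $\Sigma$ for large $R$. So $h$ has a discrete eigenvector with $J_3=m_0+l$. This proves the first assertion.

Now let $\phi\in\mathcal E_J$ be a unit vector, for an arbitrary level $\lambda$. Put $\pi_j=-i\nabla_j$. Commuting $h$ with $D_-$ gives the sum rule
$$\langle D_-\phi,(h-\lambda)D_-\phi\rangle=2(N-1)-2J-2\sum_{i<j<N}\langle\phi,X_{ij}\phi\rangle, \tag{30}$$
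where $X_{ij}=(x_i\times\pi_j+x_j\times\pi_i)_3$. We show that the last sum is bounded uniformly in the level. It is empty if $N=2$, so let $N\ge3$.

Let $r_2$ be the second largest of $|x_1|,\dots,|x_{N-1}|$. On functions supported in $r_2\ge R$, the IMS formula gives $h\ge\Sigma_{N-2}-C/R$. By (F1), $\Sigma_{N-2}>\Sigma>\lambda$. For $F=(r_2-R)_+$ we have
$$\langle F\phi,(h-\lambda)F\phi\rangle=\||\nabla F|\phi\|^2\le1 .$$
Hence $\|r_2\phi\|\le C$ uniformly in the level. The same is true of $\|\nabla\phi\|$.

Next consider
$$F_{ij}=(x_i\times x_j)_3\,\mathsf s,\qquad \mathsf s=\frac{|x_i|^2-|x_j|^2}{1+|x_i|^2+|x_j|^2}.$$
The current of an eigenfunction is divergence free, so $\operatorname{Re}\langle\phi,\nabla F_{ij}\cdot\pi\,\phi\rangle=0$. On the other hand,
$$X_{ij}-\nabla F_{ij}\cdot\pi=(1-\mathsf s)(x_i\times\pi_j)_3+(1+\mathsf s)(x_j\times\pi_i)_3-(x_i\times x_j)_3\,\nabla\mathsf s\cdot\pi .$$
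The coefficients on the right are bounded by $C(1+\min(|x_i|,|x_j|))\le C(1+r_2)$. Therefore $|\langle\phi,X_{ij}\phi\rangle|\le C$.

For large $J$, the expression (30) is thus negative. So $D_-\phi$ has a spectral component below $\lambda$, where the spectrum of $h$ is discrete. This means that $P_{\lambda'}D_-\phi\ne0$ for some level $\lambda'<\lambda$, and hence $\phi\notin\mathcal N$. $\square$

**Theorem 6.** *For every $N\ge2$ and every $Z>N-1$, the Hamiltonian (1) has infinitely many resonances with strictly negative imaginary part. They accumulate at every level with $J\ge J_0$. There are infinitely many such levels, so the resonances also accumulate at the double ionization threshold $\Sigma$.*

*Proof.* Combine Theorem 4 and Lemma 4, and recall that the levels can accumulate only at $\Sigma$. The sign of the imaginary parts follows from (F2). $\square$

AMS Classification Numbers: Primary 81V45, 35B34; Secondary 81Q12, 47A56.
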